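\documentclass{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{teor}{Theorem}[section]
\newtheorem{cor}[teor]{Corollary}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{remark}[teor]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\qbar}{\overline{\Q}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\inv}{\operatorname{inv}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
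\newcommand{\cX}{{\mathcal X}}
\newcommand{\gp}{{\mathfrak p}}

\begin{document}

\title[Shimura curves and Tate-Shafarevich groups]
{Shimura curves, finite dilogarithms and Tate-Shafarevich groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct everywhere locally trivial torsors under the Jacobian
$J_D$ of the Shimura curve of discriminant $D$, and we compute their
Cassels-Tate pairing in terms of an Eichler mass and the dilogarithm
of a finite field. We deduce that every finite abelian group embeds
in some $\Sha(J_D)$, that $\Sha(J_D)$ has large rank and large
exponent for almost all $D$, and that infinitely often it has
elements of prime order greater than $D^{1/4}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $B$ be an indefinite division quaternion algebra over $\Q$, let
$D$ be its discriminant and let $X_D/\Q$ be the Shimura curve
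attached to a maximal order of $B$. Write $J_D$ for its Jacobian.
When $X_D$ has genus one it is a nontrivial torsor under $J_D$, and
Gonz\'alez and Rotger \cite{GR} completed the list of equations for
these torsors. Their nontriviality can already be seen over $\R$.
This article is about the torsors under $J_D$, in any genus, whose
nontriviality cannot be seen over any completion of $\Q$. In other
words, it is about the Tate-Shafarevich group $\Sha(J_D)$.

Write $D=pM$ with $p\ge 5$ prime, and let $m$ be a prime power
dividing the numerator of $(p+1)/12$. Assume for the moment that $m$
is odd. The Shimura covering of $X_D$ at $p$ provides a map
$\mu_m\to J_D$ and hence, by Kummer theory, a homomorphism
$s:\Q^*\to H^1(\Q,J_D)$. We show that $s$ sends $\Z[1/M]^*$ into
$\Sha(J_D)$, and our main result, Theorem \ref{main}, computes the
Cassels-Tate pairing of these classes. When both $x$ and $1-x$ lie in
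$\Z[1/M]^*$, it reads
$$
\langle s(x),s(1-x)\rangle=\pm\,\frac{(p+1)\,\varphi(M)}{6m}\cdot
\frac1m\,\ind\prod_{j=1}^{m-1}\bigl(1-\zeta^j x^{1/m}\bigr)^j .
$$
Here $\zeta\in\F_{p^2}^*$ has order $m$, the root $x^{1/m}$ is taken
in $\F_p$, and $\ind:\F_{p^2}^*\to\Z/m\Z$ is a discrete logarithm.
The product is the cyclic quantum dilogarithm. By a theorem of
Calegari, Garoufalidis and Zagier \cite{CGZ}, it detects the Bloch
group of $\F_p$, which is cyclic of order $p+1$ up to $2$-torsion.

The formula has the following consequences. None of them depends on
the finiteness of $\Sha$ or on any other conjecture.

\begin{itemize}
\item Every finite abelian group embeds in $\Sha(J_D)$ for infinitely
many $D$ (Theorem \ref{every}).

\item Given $k$, for almost all $D$ there are at least $k$ primes
$\ell$ such that $\Sha(J_D)$ contains $(\Z/\ell\Z)^k$ (Theorem
\ref{almost}).

\item For infinitely many $D$, the group $\Sha(J_D)$ has an element
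of prime order greater than $D^{1/4}$ (Theorem \ref{large}).

\item If $78\mid D$ and $7\nmid\varphi(D)$, then $\Sha(J_D)$ contains
$(\Z/7\Z)^2$. Statements of this kind follow from one short
computation in $\F_{p^2}$ (Corollary \ref{examples}).
\end{itemize}

Little seems to have been known about these groups. Poonen and Stoll
\cite[Section 10.1]{PS} proved that the order of $\Sha(J_D)$ is a
square if it is finite, and Jordan and Livn\'e \cite{JL2} found
Atkin-Lehner quotients for which it is twice a square if finite.
Elements of arbitrary prime order have been constructed in other
families of abelian varieties over $\Q$. Shnidman and Weiss \cite{SW}
use quadratic twists of factors of $J_0(N)$, and Flynn and Shnidman
\cite{FS} use isogenous covers of superelliptic Jacobians with
carefully chosen parameters. Our classes lie on $J_D$ itself, with no
twist and no isogeny, and the formula applies to a given $D$.

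Computing the Cassels-Tate pairing on classes that come from the
kernel of an isogeny is an idea of Cassels, developed by McCallum
\cite{Mc} and Fisher \cite{Fi}. These are the closest precedents of
our method. In the present situation the pairing is a triple product,
in which the vanishing of a symbol in $K_2$ produces an invariant at
$p$. Related triple products appear in the work of Morgan and Smith
\cite{MS} on R\'edei symbols and of Wake and Wang-Erickson \cite{WW}
on the Eisenstein ideal. The Shimura covering goes back to Jordan
\cite{Jo} and was applied to rational points by Skorobogatov
\cite{Sk}.

Our results are lower bounds. We do not determine $\Sha(J_D)$, and
the applications need $D$ to have at least four prime factors. Since
the dimension of $J_D$ grows with $D$, they have no bearing on the
open question of which primes divide the order of $\Sha$ for elliptic
curves over $\Q$.

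Section \ref{method} gives a procedure for computing the pairing on
any Jacobian that receives a map from $\mu_m$ with suitable local
behavior. Section \ref{shimura} carries it out for $J_D$, and Section
\ref{applications} contains the existence theorems. The facts that we
need on the reduction of the Shimura covering are proved in the
appendix.

\section{The Cassels-Tate pairing on classes coming from $\mu_m$}
\label{method}

Let $J$ be the Jacobian of a smooth projective geometrically
connected curve over $\Q$. Let $m>1$ be a power of a prime $\ell$ and
let $\sigma:\mu_m\to J[m]$ be a homomorphism of Galois modules. For
each place $v$ fix an embedding $\qbar\hookrightarrow\qbar_v$, with
decomposition group $G_v$. Cochains are continuous and are written
additively. For $1$-cochains we have
$$
dh(g,g')=g\,h(g')-h(gg')+h(g),\qquad
(\kappa\cup\kappa')(g,g')=\kappa(g)\otimes g\,\kappa'(g').
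$$
For $a\in\Q^*$, a choice of $a^{1/m}$ gives the Kummer cocycle
$\kappa_a(g)=g(a^{1/m})/a^{1/m}$. We let $s(a)\in H^1(\Q,J)$ be the
class of $\sigma\circ\kappa_a$.

Let $e_m$ be the Weil pairing and define the Galois invariant map
$\sigma^\vee:J[m]\to\Z/m\Z$ by $e_m(y,\sigma(\xi))=\xi^{\sigma^\vee(y)}$.
A homomorphism $f:\mu_{m^2}\to J(\qbar)$ that vanishes on $\mu_m$
takes values in $J[m]$, and we define $[f]\in\Hom(\mu_m,\Z/m\Z)$ by
$$[f](\xi^m)=\sigma^\vee(f(\xi)).$$
The map $f\mapsto[f]$ is equivariant. Choose a group homomorphism
$\tilde\sigma:\mu_{m^2}\to J[m^2]$ extending $\sigma$. Its failure to
be equivariant is measured by the cocycle
$$
c(g)=[\,g\tilde\sigma-\tilde\sigma\,]\in\Hom(\mu_m,\Z/m\Z).
$$

\subsection{Reduction to a single place}

Let $p\equiv-1\pmod m$ be an odd prime and let $M$ be a positive
integer prime to $p$. We assume the following.

\begin{enumerate}
\item[$(h_1)$] For $v=\infty$ and for $v\mid M$, the map $\sigma$
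extends to a $G_v$-equivariant homomorphism
$\lambda_v:\qbar_v^*\to J(\qbar_v)$.

\item[$(h_2)$] For every prime $v\nmid pM$, the Jacobian extends to
an abelian scheme $\cJ/\Z_v$, and $\sigma$ extends to a homomorphism
$\mu_m\to\cJ$ over $\Z_v$.
\end{enumerate}

Let $U=\Z[1/M]^*$ if $\ell$ is odd, and let $U$ be the group of
squares in $\Z[1/M]^*$ if $\ell=2$. Every element of $U$ has order
prime to $\ell$ in $\F_p^*$, so it is an $m^2$-th power in $\Q_p$.

Fix a generator $\zeta$ of $\mu_m$, a Frobenius element $F\in G_p$,
and an element $\tau$ of the inertia group at $p$ with
$\tau(p^{1/m})=\zeta p^{1/m}$. Let $G$ be the Galois group of the
maximal extension of $\Q$ unramified outside $\ell M\infty$. By a
{\em trivialization} for a pair $a,b\in U$ we mean a cochain
$$h:G\to\mu_m\otimes\mu_m\quad\text{with}\quad dh=\kappa_a\cup\kappa_b$$
for some choice of the Kummer cocycles. Its {\em symbol}
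$\Lambda(h)\in\Z/m\Z$ is defined by
$$h(F^2)=\Lambda(h)\,\zeta\otimes\zeta .$$

\begin{prop}\label{general}
Under $(h_1)$ and $(h_2)$ we have $s(U)\subset\Sha(J)[m]$. Suppose
that $c(\tau)(\zeta)=2\gamma$ with $\gamma\in\Z/m\Z$. If $h$ is a
trivialization for $a,b\in U$, then
$$\langle s(a),s(b)\rangle=\pm\,\gamma\,\Lambda(h)/m\in\Q/\Z ,$$
where the sign depends only on conventions.
\end{prop}

\noindent {\bf Proof.} Let $a\in U$. At the places in $(h_1)$ the
cocycle $\sigma\kappa_a$ is the coboundary of $\lambda_v(a^{1/m})$.
At the places in $(h_2)$ the unit $a$ defines a $\mu_m$-torsor over
$\Z_v$. Hence $s(a)$ comes from $H^1(\Z_v,\cJ)$, which vanishes by
Lang's theorem and Hensel's lemma. At $p$, the element $a$ is an
$m$-th power. Thus $s(a)\in\Sha(J)[m]$.

We next normalize $h$. If $\kappa_a$ is changed by the coboundary of
$\xi\in\mu_m$, we change $h$ by $\xi\cup\kappa_b$. If $\kappa_b$ is
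so changed, we change $h$ by $-\kappa_a\cup\xi$. Neither operation
affects $\Lambda(h)$, because $\kappa_a(F^2)=(1+p)\kappa_a(F)=0$ and
likewise $\kappa_b(F^2)=0$. We may therefore take $a^{1/m^2}$ and
$b^{1/m}$ in $\Q_p$, with $a^{1/m}=(a^{1/m^2})^m$. Let
$\tilde\kappa_a$ be the $\mu_{m^2}$-valued cocycle attached to
$a^{1/m^2}$. Then $\tilde\kappa_a$, $\kappa_a$ and $\kappa_b$ vanish
on $G_p$. As $G_p$ acts trivially on $\mu_m\otimes\mu_m$, the
restriction of $h$ to $G_p$ is now an unramified homomorphism.

We use the description of the pairing in \cite[Section 12.2]{PS}. One
chooses a cochain $\theta$ with values in $J[m^2]$ such that
$m\theta=\sigma\kappa_a$, and a $2$-cochain $\varepsilon$ such that
$d\varepsilon=d\theta\cup\sigma\kappa_b$, the cup product being taken
with respect to $e_m$. For each $v$ one chooses $Q_v\in J(\qbar_v)$
such that $m\,dQ_v=\sigma\kappa_a$ on $G_v$. Then
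$$
\langle s(a),s(b)\rangle=\sum_v\inv_v(\beta_v),\qquad
\beta_v=(\theta-dQ_v)\cup\sigma\kappa_b-\varepsilon .
$$
Take $\theta=\tilde\sigma\tilde\kappa_a$. We have
$d\theta(g,g')=(g\tilde\sigma-\tilde\sigma)(g\,\tilde\kappa_a(g'))$,
and so $d\theta\cup\sigma\kappa_b=c\cup\kappa_a\cup\kappa_b$. We can
thus take $\varepsilon=-c\cup h$, which gives
$$
\beta_v=\delta_v\cup\kappa_b+c\cup h,\qquad
\delta_v=\sigma^\vee\circ(\theta-dQ_v).
$$
If there is an element $n\in\Hom(\mu_m,\Z/m\Z)$ such that
\begin{equation}\label{split}
c=dn\quad\text{and}\quad\delta_v=n\cup\kappa_a\quad\text{on }G_v,
\end{equation}
then $\beta_v=d(n\cup h)$ and $v$ contributes nothing. We now go
through the places.

Let $v=\infty$ or $v\mid M$. Take $Q_v=\lambda_v(a^{1/m^2})$, so that
$dQ_v=\lambda_v\tilde\kappa_a$. Since $\lambda_v$ is equivariant,
(\ref{split}) holds with $n=[\tilde\sigma-\lambda_v]$.

Let $v=\ell\nmid M$, and let $J_1\subset J(\qbar_\ell)$ be the kernel
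of reduction. It is an $\ell$-divisible group, and it contains
$\sigma(\mu_m)$ because $\mu_m$ is connected over $\Z_\ell$. By
$(h_2)$ and Cartier duality, $\sigma^\vee$ extends to a map from
$\cJ[m]$ to the constant group scheme $\Z/m\Z$. Hence $\sigma^\vee$
vanishes on $J_1[m]$. Write $\sigma\kappa_a=dP$ on $G_\ell$. The
reduction of $P$ is rational over $\F_\ell$, so after subtracting a
point of $J(\Q_\ell)$ we may assume that $P\in J_1$. Choose
$Q_v\in J_1$ with $mQ_v=P$, and a homomorphism
$\lambda:\mu_{m^2}\to J_1$ extending $\sigma$. For $g\in G_\ell$,
both $g\lambda-\lambda$ and $\lambda\tilde\kappa_a-dQ_v$ take values
in $J_1[m]$. Therefore (\ref{split}) holds with
$n=[\tilde\sigma-\lambda]$.

Let $v\nmid\ell pM$ be finite. The point $mQ_v$ is fixed by inertia,
and by good reduction so are $Q_v$ and $J[m^2]$. All cochains in
$\beta_v$ then factor through the unramified quotient $\hat\Z$ of
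$G_v$, and $H^2(\hat\Z,\mu_m)=0$.

There remains $v=p$. Take $Q_p=0$, so that $\beta_p=c\cup h$. Write
$h(F)=h_0\,\zeta\otimes\zeta$, so that $\Lambda(h)=2h_0$. Pairing $c$
with the $G_p$-invariant element $\zeta\otimes\zeta$ gives the cocycle
$g\mapsto\zeta^{c(g)(\zeta)}$. This is the Kummer class of an element
of $\Q_p^*$ whose valuation is $c(\tau)(\zeta)=2\gamma$ modulo $m$.
The class $\beta_p$ is its cup product with the unramified character
that sends $F$ to $h_0$. By local class field theory,
$\inv_p(\beta_p)=\pm2\gamma h_0/m$. \hfill $\Box$

\subsection{The symbol as a dilogarithm}

Identify $\mu_m$ with a subgroup of $\F_{p^2}^*$ by reduction, and
define $\ind:\F_{p^2}^*\to\Z/m\Z$ by
$$w^{(p^2-1)/m}=\zeta^{\ind w}.$$
If $\ell$ is odd, each $x\in\F_p\setminus\{0,1\}$ has a unique $m$-th
root in $\F_p$, and we put
$$
\cL(x)=\ind\prod_{j=1}^{m-1}\bigl(1-\zeta^jx^{1/m}\bigr)^j\in\Z/m\Z .
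$$
The cochain in the next proof is a form of the $\ell$-adic
dilogarithm of \cite{NW}.

\begin{prop}\label{dilog}
Let $\ell$ be odd and suppose that $x,1-x\in U$. Then the pair
$x,1-x$ has a trivialization $h$ with $\Lambda(h)=-\cL(x)$.
\end{prop}

\noindent {\bf Proof.} Let $\alpha$ run over the $m$-th roots of $x$,
and let $\alpha_0$ be the one in $\Q_p$. Choose $y_\alpha$ with
$y_\alpha^m=1-\alpha$. Since $\prod_\alpha(1-\alpha)=1-x$, the
product of the $y_\alpha$ is an $m$-th root of $1-x$. We use this
root and $\alpha_0$ to define $\kappa_{1-x}$ and $\kappa_x$. The
numbers $\alpha$ and $1-\alpha$ are units outside $M$, so $G$ acts on
the field generated by $\mu_m$ and the $y_\alpha$. Put
$k_g(\alpha)=g(y_{g^{-1}\alpha})/y_\alpha\in\mu_m$. Then
$$
k_{gg'}(\alpha)=k_g(\alpha)\cdot g\bigl(k_{g'}(g^{-1}\alpha)\bigr),
\qquad \prod_\alpha k_g(\alpha)=\kappa_{1-x}(g).
$$
Define $h(g)=-\sum_\alpha(\alpha/\alpha_0)\otimes k_g(\alpha)$. Using
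$g(\alpha)/\alpha_0=g(\alpha/\alpha_0)\cdot\kappa_x(g)$, we obtain
$$
h(gg')-h(g)=-\sum_\alpha\frac{g(\alpha)}{\alpha_0}\otimes g\,k_{g'}(\alpha)
=g\,h(g')-\kappa_x(g)\otimes g\,\kappa_{1-x}(g').
$$
Thus $dh=\kappa_x\cup\kappa_{1-x}$. Finally, $F^2$ fixes every
$\alpha$, and $k_{F^2}(\alpha)$ reduces to
$y_\alpha^{p^2-1}=\zeta^{\ind(1-\alpha)}$. Summing over
$\alpha=\zeta^j\alpha_0$ gives $\Lambda(h)=-\cL(x)$. \hfill $\Box$

\section{Jacobians of Shimura curves}\label{shimura}

Let $D=pM$ be the product of an even number of distinct primes, with
$p\ge5$ prime. Put $n_p=(p+1)/\gcd(p+1,12)$, and let $m>1$ be a power
of a prime $\ell$ with $m\mid n_p$. Let $\cX/\Z$ be Drinfeld's model
of $X=X_D$. The Shimura covering is a class
$\chi\in H^1(\cX[1/p],\Z/m\Z)$, constructed in the appendix. Through
$$H^1(X_{\qbar},\Z/m\Z)=\Hom(\mu_m,H^1(X_{\qbar},\mu_m))=\Hom(\mu_m,J_D[m])$$
it gives an equivariant map $\sigma:\mu_m\to J_D[m]$. We keep the
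notation $s$, $U$, $c$ of Section \ref{method}.

In order to apply Proposition \ref{general} we rely on the following
facts.

\begin{itemize}
\item The scheme $\cX$ is proper and flat over $\Z$, and smooth over
$\Z[1/D]$. For $q\mid D$ it is semistable over
$W(\overline{\F}_q)$, and all components of its special fibre are
rational. Frobenius acts on the dual graph $\Gamma_q$ as an
involution. The Jacobian is uniformized over $\Q_q$ by the unramified
torus with cocharacter group $H^1(\Gamma_q,\Z)$. See \cite{BC},
\cite{Ku} and \cite[Section 4]{JL1}.

\item Let $w(e)$ be the length of an edge $e$ of $\Gamma_p$, so that
the corresponding node has equation $v_0v_1=p^{w(e)}$. The edges
correspond to the ideal classes of an Eichler order of level $p$ in
the definite quaternion algebra of discriminant $M$, and $2w(e)$ is
the number of units in the associated order \cite{Ku}, \cite{JL1}.
Eichler's mass formula gives
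\begin{equation}\label{mass}
\sum_e\frac1{w(e)}=\frac{(p+1)\,\varphi(M)}{12}.
\end{equation}

\item Let $n$ be prime to $p$, and orient each edge of $\Gamma_p$
from the branch $v_0=0$ to the branch $v_1=0$. Over $\qbar_p$, a class
$y\in J_D[n]=H^1(X_{\qbar},\mu_n)$ restricts on the annulus at $e$ to
the Kummer class of a power $v_1^{r_e}$. The chain
$\res(y)=\sum r_e\,e$ is a cycle modulo $n$. Put
$(r,r')=\sum w(e)\,r_er'_e$. If an element $\tau$ of inertia satisfies
$\tau(p^{1/n})=\xi p^{1/n}$, the Picard-Lefschetz formula
\cite[Expos\'es IX and XV]{SGA} states that
\begin{equation}\label{PL}
e_n(\tau y-y,\,y')=\xi^{\pm(\res y,\,\res y')}.
\end{equation}
\end{itemize}

\begin{lema}\label{hyp}
The map $\sigma$ satisfies $(h_1)$ and $(h_2)$.
\end{lema}

\noindent {\bf Proof.} For $v\nmid D$, the torsor $\chi$ on the
smooth curve $\cX_{\Z_v}$ attaches a line bundle to each character of
$\Z/m\Z$. This gives $(h_2)$.

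For $(h_1)$ we use a remark on lattices. Let $\iota$ be an involution
of a lattice $L$, and suppose that $\iota x-x=2my$ with $x,y\in L$.
Then $\iota y=-y$, and $x+my$ is invariant. Hence an element of
$L/mL$ that lifts to an invariant element of $L/2mL$ also lifts to an
invariant element of $L$. By Proposition \ref{cover}, $\chi$ lifts to
a class $\chi'\in H^1(\cX[1/p],\Z/2m\Z)$.

Let $q\mid M$. The covering $\chi'$ is \'etale on the special fibre at
$q$, whose components are rational. So it comes geometrically from a
covering of $\Gamma_q$, that is, from an element of
$H^1(\Gamma_q,\Z/2m\Z)$. This element is invariant under Frobenius
because $\chi'$ is defined over $\Q$. By the remark, $\chi$ lifts to
an invariant element of $H^1(\Gamma_q,\Z)$. This is a cocharacter of
the uniformizing torus defined over $\Q_q$, and its composite with the
uniformization is the required $\lambda_q$.

In the same way, $\chi$ lifts to an element $x\in H^1(X(\C),\Z)$
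invariant under complex conjugation. Since
$J_D(\C)=H^1(X(\C),\Z)\otimes S^1$, we can take
$\lambda_\infty(z)=x\otimes z/|z|$. \hfill $\Box$

\begin{lema}\label{ram}
We have $c(\tau)(\zeta)\equiv\pm\dfrac{(p+1)\,\varphi(M)}{3m}\pmod m$.
\end{lema}

\noindent {\bf Proof.} By Proposition \ref{residue}, the vertices of
$\Gamma_p$ are of two types, every edge can be oriented from type $0$
to type $1$, and the lengths are prime to $m$. Moreover, the chain
$z=\sum_e w(e)^{-1}e$, taken modulo $m^2$, satisfies
$\res\sigma(\zeta)\equiv\pm2z\pmod m$. For any cycle $r$, the number
$(z,r)=\sum_e r_e$ is the sum of the coefficients of $\partial r$ at
the vertices of type $1$. Hence $(z,r)=0$.

Define $\xi$ by $\tau(p^{1/m^2})=\xi p^{1/m^2}$, so that
$\xi^m=\zeta$. Put $y=\tilde\sigma(\xi)$ and $r=\res(y)$, a cycle
modulo $m^2$. As $my=\sigma(\zeta)$, we have $\pm r=2z+mr'$ for some
chain $r'$. Therefore, modulo $m^2$,
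$$
0=(mr',mr')=(\pm r-2z,\pm r-2z)=(r,r)+4(z,z).
$$
On the other hand,
$$
e_{m^2}(\tau y-y,\,y)=e_m(\tau y-y,\,\sigma(\zeta))
=\zeta^{c(\tau)(\zeta)}=\xi^{m\,c(\tau)(\zeta)} .
$$
By (\ref{PL}) we get $m\,c(\tau)(\zeta)\equiv\pm4(z,z)\pmod{m^2}$,
and $(z,z)$ is the mass (\ref{mass}). \hfill $\Box$

\medskip

Note that $(p+1)\varphi(M)/6m$ is an $\ell$-adic integer, since
$m\mid n_p$.

\begin{teor}\label{main}
The map $s$ sends $U$ into $\Sha(J_D)[m]$. If $h$ is a trivialization
for $a,b\in U$, then
$$
\langle s(a),s(b)\rangle=\pm\,\frac{(p+1)\,\varphi(M)}{6m}\cdot
\frac{\Lambda(h)}m ,
$$
with a sign independent of $a$, $b$ and $h$. In particular, if $\ell$
is odd and $x,1-x\in\Z[1/M]^*$, then
$$
\langle s(x),s(1-x)\rangle=\mp\,\frac{(p+1)\,\varphi(M)}{6m}\cdot
\frac{\cL(x)}m .
$$
\end{teor}

\noindent {\bf Proof.} By Lemmas \ref{hyp} and \ref{ram}, Proposition
\ref{general} applies with $\gamma=\pm(p+1)\varphi(M)/6m$. The second
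formula follows from Proposition \ref{dilog}. \hfill $\Box$

\begin{cor}\label{criterion}
Let $\ell\ge5$ divide $p+1$ but not $\varphi(D)$, and let $m$ be the
exact power of $\ell$ dividing $p+1$. If $x,1-x\in\Z[1/M]^*$ and
$\cL(x)\not\equiv0\pmod\ell$, then $s(x)$ and $s(1-x)$ generate a
direct summand of $\Sha(J_D)$ isomorphic to $(\Z/m\Z)^2$.
\end{cor}

\noindent {\bf Proof.} The Cassels-Tate pairing is antisymmetric
\cite{PS}, hence alternating on elements of odd order. The value
$\langle s(x),s(1-x)\rangle$ has order $m$. So the two classes span a
copy of $(\Z/m\Z)^2$ on which the pairing is perfect, and its
orthogonal is a complement. \hfill $\Box$

\begin{cor}\label{examples}
If $78\mid D$ and $7\nmid\varphi(D)$, then $(\Z/7\Z)^2$ is a direct
summand of $\Sha(J_D)$. If $114$ or $174$ divides $D$ and
$5\nmid\varphi(D)$, then $(\Z/5\Z)^2$ is a direct summand of
$\Sha(J_D)$.
\end{cor}

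\noindent {\bf Proof.} Take $x=3$, so that $1-x=-2$. Conjugation in
$\F_{p^2}$ inverts $\zeta$ and changes the sign of $\ind$. Hence
$\cL(3)=2\ind P$, where
$P=\prod_{j=1}^{(m-1)/2}(1-\zeta^j3^{1/m})^j$. The computations are
collected in the next table.
$$
\begin{array}{|c|c|c|c|c|c|}
\hline p&m&\zeta+\zeta^{-1}&3^{1/m}&P&\operatorname{Tr}(P^{p-1})\\
\hline 13&7&7&3&-2+4\zeta&8\\
\hline 19&5&4&10&8-2\zeta&14\\
\hline 29&5&5&2&6-8\zeta&4\\
\hline
\end{array}
$$
\centerline{\em Table 1. The dilogarithm of $3$.}
\medskip

If $\ind P$ were $0$, the norm one element $P^{p-1}$ would have order
dividing $(p+1)/m$, which is $2$, $4$ or $6$. Its trace would then be
$0$, $\pm1$ or $\pm2$. This does not happen, so Corollary
\ref{criterion} applies. \hfill $\Box$

\begin{remark}
The corollary covers $D=546$, $858$, $570$ and $870$. In the tables of
\cite{Cr} these conductors carry elliptic curves whose
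Tate-Shafarevich groups have analytic order $49$, $49$, $25$ and $25$.
We do not use this, and we have not proved that the classes correspond.
\end{remark}

\begin{remark}
Let $N$ be prime to $D$. Pulling back along $X_0(D,N)\to X_D$
multiplies the Cassels-Tate pairing by the degree of this map. So
Theorem \ref{main} holds for the Jacobian of $X_0(D,N)$, with the
additional factor $N\prod_{q\mid N}(1+1/q)$.
\end{remark}

\section{Large Tate-Shafarevich groups}\label{applications}

We shall use the following observation. Suppose that $n$ elements of
$\Sha(J_D)[m]$ have Gram matrix $(\ell^e/m)A$, with
$A\in\GL_n(\Z_\ell)$ and $\ell^e\mid m$. The finite group that they
generate then maps onto $(\Z/m\ell^{-e}\Z)^n$, and therefore contains
a copy of this group.

Fix distinct primes $q_1,\dots,q_{2t}$. Put $E=2\prod(q_i-1)$ and
$a_i=q_i^E$. Fix a generator of $\hat\Z(1)$, and use it to identify
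$\Z_\ell(1)$ and $\Z_\ell(2)$ with $\Z_\ell$. Let $\omega$ be the
cyclotomic character and let $\Omega$ be the block diagonal matrix
with $t$ blocks
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

For a prime $\ell$, let $S=\{q_1,\dots,q_{2t},\ell\}$ and let $G_S$ be
the Galois group of the maximal extension of $\Q$ unramified outside
$S$ and $\infty$. Let $\kappa_i:G_S\to\Z_\ell(1)$ be a Kummer cocycle
of $a_i$. By Tate's theorem \cite{Ta},
$$H^2(G_S,\Z_\ell(2))\simeq K_2(\Z[1/S])\otimes\Z_\ell .$$
This group is killed by $E$, because $K_2(\Z[1/S])$ is an extension of
$\bigoplus_{q\in S}\F_q^*$ by $\Z/2\Z$. We can therefore choose
cochains $h_{ij}:G_S\to\Z_\ell(2)$ with $dh_{ij}=\kappa_i\cup\kappa_j$.
Put
$$H_\ell(g)=\bigl(h_{ij}(g^2)\bigr)_{i,j}.$$
If all the $q_i$ divide $M$, then $a_i\in U$ and the $h_{ij}$ reduce
modulo $m$ to trivializations. By Theorem \ref{main}, the Gram matrix
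of the classes $s(a_i)$ is, up to a unit of $\Z_\ell$,
\begin{equation}\label{gram}
\frac{(p+1)\,\varphi(M)}{6m}\cdot\frac{H_\ell(F)}m .
\end{equation}
Here $F$ can be any Frobenius element at $p$, since the embedding
$\qbar\hookrightarrow\qbar_p$ was arbitrary.

\begin{lema}\label{move}
There is an element $z\in\Gal(\qbar/\Q^{\mathrm{ab}})$ such that, for
all primes $\ell$, all $g\in\Gal(\qbar/\Q)$ and all $\nu\in\Z$,
$$
H_\ell(gz^\nu)=H_\ell(g)+4\nu E^2\,\omega(g)^2\,(1+\omega(g)^2)\,\Omega .
$$
\end{lema}

\noindent {\bf Proof.} If a real radical of a positive rational number
lies in $\Q^{\mathrm{ab}}$, it is totally real, and so its square is
rational. By Kummer theory there are therefore elements
$g_j\in\Gal(\qbar/\Q^{\mathrm{ab}})$ such that, for every $\ell$, we
have $\kappa_j(g_j)=2E$ and $\kappa_i(g_j)=0$ for $i\ne j$. Put
$z=\prod_{k=1}^t[g_{2k-1},g_{2k}]$. The identity
\begin{equation}\label{law}
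h_{ij}(gg')=h_{ij}(g)+\omega(g)^2h_{ij}(g')-\omega(g)\,\kappa_i(g)\,\kappa_j(g')
\end{equation}
gives $h_{ij}([g,g'])=\kappa_i(g')\kappa_j(g)-\kappa_i(g)\kappa_j(g')$
whenever $\omega(g)=\omega(g')=1$. Hence $\omega(z)=1$,
$\kappa_i(z)=0$ and $(h_{ij}(z))=4E^2\Omega$. By (\ref{law}) again,
$$h_{ij}(g^2)=(1+\omega(g)^2)\,h_{ij}(g)-\omega(g)\,\kappa_i(g)\,\kappa_j(g).$$
Replacing $g$ by $gz^\nu$ leaves $\omega(g)$ and $\kappa_i(g)$
unchanged, and adds $\nu\,\omega(g)^2h_{ij}(z)$ to $h_{ij}(g)$.
\hfill $\Box$

\begin{teor}\label{every}
Let $M$ be any product of $2t+1$ distinct primes and let $n\ge1$. For
all primes $p$ in a set of positive density, $\Sha(J_{pM})$ contains
$(\Z/n\Z)^{2t}$.
\end{teor}

\noindent {\bf Proof.} Take $2t$ of the prime factors of $M$ as the
$q_i$. Let $g_\infty$ be a complex conjugation and put
$g=g_\infty z$. Since $g_\infty^2=1$, we have $H_\ell(g_\infty)=0$.
Thus $\omega(g)=-1$ and $H_\ell(g)=8E^2\Omega$ for all $\ell$.

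For each $\ell\mid n$ put $e=v_\ell(8E^2)$ and
$k=e+v_\ell(n\,\varphi(M))+3$. By Chebotarev's theorem, the primes
$p\nmid6nM$ in a set of positive density have a Frobenius element $F$
such that, for all $\ell\mid n$,
$$p\equiv-1,\qquad H_\ell(F)\equiv8E^2\Omega\pmod{\ell^k}.$$
Then $H_\ell(F)\in\ell^e\GL_{2t}(\Z_\ell)$. Let $m$ be the exact power
of $\ell$ dividing $n_p$. We have $v_\ell(m)\ge k-2$ and
$v_\ell((p+1)/6m)\le1$. By (\ref{gram}) and the observation above,
$\Sha(J_{pM})$ contains $(\Z/\ell^j\Z)^{2t}$ with
$$j\ge k-2-e-1-v_\ell(\varphi(M))=v_\ell(n).$$
\hfill $\Box$

\begin{teor}\label{almost}
Let $k\ge1$. For all discriminants $D$ outside a set of relative
density zero, there are at least $k$ primes $\ell>k$ such that
$\Sha(J_D)$ contains $(\Z/\ell\Z)^k$.
\end{teor}

\noindent {\bf Proof.} The discriminants have positive density among
the integers, so it is enough to bound exceptional sets of integers.
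Fix $t$ with $2t\ge k$. The density of the integers with fewer than
$2t$ prime factors below $Y$ tends to $0$ as $Y\to\infty$. It
therefore suffices to fix $q_1,\dots,q_{2t}$ and to prove the claim
for all but $o(T)$ of the discriminants $D\le T$ divisible by these
primes. The constants below may depend on the $q_i$.

Let $\ell>\max(E,4t,q_1,\dots,q_{2t})$ be prime. By (\ref{law}), the
reductions modulo $\ell$ of $\omega$, $\kappa_i$ and $h_{ij}$ cut out a
Galois extension $K_\ell/\Q$. It is unramified outside $S$ and
$\infty$, and its degree is at most $\ell^{1+2t+4t^2}$. If
$\omega(g)\equiv-1\pmod\ell$, Lemma \ref{move} shows that
$\det H_\ell(gz^\nu)$ is, modulo $\ell$, a polynomial in $\nu$ of
degree exactly $2t$. So a proportion at least
$(1-2t/\ell)/(\ell-1)\ge1/(2\ell)$ of the elements of
$\Gal(K_\ell/\Q)$ satisfy
$$\omega(g)\equiv-1,\qquad\det H_\ell(g)\not\equiv0\pmod\ell.$$
Let $\cP_\ell$ be the set of primes outside $S$ that have such a
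Frobenius element. Suppose that $D$ has a prime factor $p\in\cP_\ell$
and no prime factor congruent to $1$ modulo $\ell$. Let $m$ be the
exact power of $\ell$ dividing $p+1$. Then (\ref{gram}) shows that
$\Sha(J_D)$ contains $(\Z/m\Z)^{2t}$.

The root discriminant of $K_\ell$ is at most
$[K_\ell:\Q]\,\ell\prod q_i$ by \cite[Proposition 6]{Se}, so it is
bounded by a fixed power of $\ell$. The effective Chebotarev theorem
\cite{LO}, together with Stark's bound for the exceptional zero
\cite{St}, gives a constant $A$ such that
$$
\#\{p\in\cP_\ell:p\le y\}\ge\frac y{4\ell\log y}
\qquad\text{for }\log y\ge\ell^A.
$$
Put $L=\log\log T$ and let $\ell$ run over the primes in $(L^2,2L^2]$.
The sum $\eta=\sum1/\ell$ has order of magnitude $1/\log L$. For large
$T$, partial summation and the Brun-Titchmarsh inequality give
$$
\sum_{p\in\cP_\ell,\ p\le T}\frac1p\ge\frac L{5\ell},\qquad
\sum_{p\equiv\pm1\ (d),\ p\le T}\frac1p\ll\frac L{\varphi(d)}.
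$$

By the second estimate, the number of integers up to $T$ having two
distinct prime factors congruent to $\pm1$ modulo the same $\ell$ is
$\ll T\sum_\ell L^2/\ell^2\le T\eta=o(T)$. We discard them. Let $\cP$
be the set of primes up to $T$ that lie in some $\cP_\ell$. A prime in
$\cP_\ell\cap\cP_{\ell'}$ is congruent to $-1$ modulo $\ell\ell'$, and
so
$$\sum_{p\in\cP}\frac1p\ge\frac{L\eta}5-O(L\eta^2)\longrightarrow\infty .$$
By the Tur\'an-Kubilius inequality, all but $o(T)$ integers up to $T$
have at least $k$ prime factors in $\cP$. If $D$ is such an integer
and was not discarded, these factors belong to $k$ different sets
$\cP_\ell$, and $D$ has no prime factor congruent to $1$ modulo any of
these $\ell$. \hfill $\Box$

\medskip

In the last two proofs $\ell$ is very small in comparison with $p$.
The dilogarithm formula allows us to dispense with Chebotarev's
theorem and to take $\ell$ as large as a power of $p$.

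\begin{teor}\label{large}
There are infinitely many $D$ such that $\Sha(J_D)$ contains
$(\Z/\ell\Z)^2$ for some prime $\ell>D^{1/4}$.
\end{teor}

\noindent {\bf Proof.} By \cite{BH}, there are infinitely many primes
$p$ such that $p+1$ has a prime factor $\ell>p^{2/3}$. Take such a $p$
large, and let $m=\ell$. Note that $\ell^2\nmid p+1$.

Put $D_\zeta(y)=\prod_{j=1}^{\ell-1}(1-\zeta^jy)^j$. By
\cite[Theorem 5.2]{CGZ}, the rule
$[x]\mapsto D_\zeta(x^{1/\ell})/D_\zeta(1)$ induces an isomorphism
from the Bloch group of $\F_p$ modulo $\ell$ onto
$\F_{p^2}^*/\F_{p^2}^{*\ell}$. For $\ell\ge5$ the element
$D_\zeta(1)$ is an $\ell$-th power, and the symbols $[0]$, $[1]$ and
$[\infty]$ have trivial image. Hence $\cL(\bar x)\ne0$ for some
$\bar x\in\F_p\setminus\{0,1\}$.

By Thue's lemma, $\bar x$ is the reduction of a fraction $x=u/v$ with
$0<|u|,|v|<\sqrt p$. Let $M$ be the product of the primes dividing
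$uv(v-u)$. If their number is even, multiply $M$ by the least prime
not dividing it, which is $O(\log p)$. Then $D=pM$ is a discriminant
and $D\ll p^{5/2}\log p$, so that $\ell>D^{1/4}$. Every prime factor
of $M$ is smaller than $2\sqrt p<\ell$, and thus
$\ell\nmid\varphi(D)$. Corollary \ref{criterion} now applies.
\hfill $\Box$

\section{Appendix: The Shimura covering and its reduction}

Let $\cO$ be a maximal order of $B$. Let $\cM/\Z$ be Drinfeld's moduli
stack of abelian surfaces with a special action of $\cO$
(cf.\,\cite[Part III]{BC}). Its coarse moduli scheme is $\cX$. Let
$\gp$ be the two-sided ideal of $\cO$ with $\gp^2=p\,\cO$, and identify
$\cO/\gp$ with $\F_{p^2}$. We keep $m$, $\zeta$ and $\ind$ as above.

Let $A$ be the universal abelian surface. Over $\cM[1/p]$ the group
$A[\gp]$ is an \'etale sheaf of $\F_{p^2}$-vector spaces of dimension
one. Its nonzero sections form an $\F_{p^2}^*$-torsor. We let $\chi$
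be the $\Z/m\Z$-torsor obtained from it through $\ind$.

\begin{prop}\label{cover}
The torsor $\chi$ descends to an \'etale torsor over $\cX[1/p]$, and
it lifts to a class in $H^1(\cX[1/p],\Z/2m\Z)$.
\end{prop}

\noindent {\bf Proof.} \'Etale locally on $\cX$, the stack $\cM$ is
the quotient of a scheme by the automorphism group of a geometric
point. So an \'etale torsor descends if these groups act trivially on
its fibres.

The $\cO$-linear endomorphisms of a geometric point form an order in
$\Q$, in an imaginary quadratic field or in a definite quaternion
algebra. Every automorphism $u$ thus satisfies $u^6=\pm1$. It acts on
$A[\gp]$ by a scalar whose class in the cyclic group
$\F_{p^2}^*/\F_p^*$ is killed by $6$. This scalar has trivial image in
the quotient of $\F_{p^2}^*$ of order $n'=(p+1)/\gcd(p+1,6)$, so the
corresponding torsor of degree $n'$ descends. Now $m\mid n'$, and
$2m\mid n'$ if $m$ is even. If $m$ is odd, the map
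$\Z/2m\Z\to\Z/m\Z$ splits. \hfill $\Box$

\medskip

The local equation in the next proof is the one found by Teitelbaum
\cite{Te} for the first Drinfeld covering of the $p$-adic upper half
plane. See also \cite{Pa}.

\begin{prop}\label{residue}
The vertices of $\Gamma_p$ fall into two types, $0$ and $1$, and every
edge joins vertices of different types. The lengths $w(e)$ are prime
to $m$. If all edges are oriented from type $0$ to type $1$, then
$$\res\sigma(\zeta)=\pm\sum_e\frac2{w(e)}\,e\pmod m .$$
\end{prop}

\noindent {\bf Proof.} Work over $W=W(\overline{\F}_p)$. Let $\Pi$ be
a uniformizer of $\cO\otimes\Z_p$ that normalizes the subring
$W(\F_{p^2})$. Under this subring the Lie algebra of $A$ is the sum of
two line bundles $L_0$ and $L_1$, and $\Pi$ maps each to the other.
Drinfeld's theorem \cite{BC} gives the following description. On each
component of the special fibre, $\Pi$ vanishes identically on exactly
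one of the $L_i$, and we call $i$ the type of the component. At a node,
the complete local ring of $\cM$ is
$$R=W[[u_0,u_1]]/(u_0u_1-p),$$
and in suitable bases $\Pi$ acts on $L_i$ as multiplication by $u_i$.
The branch $u_i=0$ thus has type $i$, which proves the first claim.

The automorphism group of this point, taken modulo $\pm1$, has order
$w(e)\in\{1,2,3\}$. If $w(e)=2$ or $3$, an Eichler order of level $p$
contains a root of unity of order $4$ or $3$ respectively. Then
$p\equiv1$ modulo $4$ or $3$, so $w(e)$ is prime to $n_p$. The ring of
invariants in $R$ is $W[[v_0,v_1]]/(v_0v_1-p^{w(e)})$, where $v_i$ is a
unit multiple of $u_i^{w(e)}$.

The group $A[\gp]$ over $R$ is a finite flat $\F_{p^2}$-vector space
scheme of rank $p^2$, and it is generically \'etale. By
\cite[Proposition 1.2.2 and Corollaire 1.5.1]{Ra} it is given by
equations
$$X_0^p=d_0X_1,\qquad X_1^p=d_1X_0,\qquad d_0,d_1\in R,$$
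where $\F_{p^2}^*$ acts on $X_0$ and $X_1$ through its two fundamental
characters. Its cotangent module along the zero section is
$R/d_1\oplus R/d_0$. This module is also the cokernel of $\Pi$ on the
dual of the Lie algebra, which is $R/u_0\oplus R/u_1$. We compare the
eigenspaces. For a numbering of the two characters that does not
depend on the node, it follows that $d_i$ is a unit multiple of $u_i$.

The nonzero points of $A[\gp]$ over $R[1/p]$ satisfy
$X_0^{p^2-1}=d_0^pd_1$, and the units of $R$ are $m$-th powers. Up to a
sign independent of the node, the $\mu_m$-torsor $\sigma(\zeta)$ is
therefore the Kummer class of
$$u_0^p\,u_1=u_0^{p+1}\cdot u_1^2/p .$$
Since $m\mid p+1$, over $\qbar_p$ this is the class of $u_1^2$. On the
other hand, the class of $v_1^{r_e}$ pulls back to that of
$u_1^{w(e)r_e}$. Hence $w(e)\,r_e\equiv\pm2\pmod m$, with the same
sign for all $e$. \hfill $\Box$

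\end{document}
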